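# A Berger theorem and a Berger list for normal holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Olmos's 1994 conjecture: a full irreducible homogeneous submanifold of a sphere, of dimension at least two, with non-transitive normal holonomy is an orbit of an s-representation. We also determine, up to trivial summands, the restricted normal holonomy representations of all submanifolds of real space forms. None of the eleven candidates left open by Heintze and Olmos in 1992 occurs.

## 1. Introduction

An *s-representation* is the isotropy representation of a simply connected semisimple Riemannian symmetric space. Olmos [O1] proved that the restricted normal holonomy group of a submanifold of a space form acts, up to a trivial summand, as an s-representation. Below, "normal holonomy" always means the restricted group, and "transitive" means transitive on the unit sphere of the normal space.

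Console and Di Scala [CD] recall two basic problems about this group and formulate their complex analogues. The complex Berger-type conjecture of [CD] was proved in [CDO2]. We solve the two real problems.

**The Berger problem.** Olmos [O2] conjectured part (i) of Theorem A below. It was known in the following cases:

- the normal holonomy in the sphere fixes a nonzero vector [O2];
- the dimension is 2 or 3, or the normal holonomy is irreducible and the codimension is maximal [BCO, OR1];
- some non-transitive irreducible factor satisfies a rationality condition on the shape operators [OR2].

**Theorem A.** *Let $M$ be a homogeneous submanifold of a space form, of dimension at least 2 and positive codimension.*

*(i) If $M\subset S^{N-1}$ is full and irreducible in $\mathbb R^N$, and its normal holonomy in the sphere is not transitive, then $M$ is an orbit of an s-representation.*

*(ii) If $M\subset\mathbb R^N$ is full, irreducible and not contained in a sphere, its normal holonomy is transitive.*

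*(iii) If $M\subset H^N$, its normal holonomy is transitive or fixes a nonzero vector.*

**The realization problem.** Heintze and Olmos [HO] showed that every irreducible s-representation is the normal holonomy, in the sphere, of an orbit of an s-representation, with exactly eleven exceptions. These belong to
$$
\begin{gathered}
G_2/SO(4),\quad F_4/Spin(9),\quad F_4/Sp(3)Sp(1),\quad E_6/SU(6)Sp(1),\quad E_6/Spin(10)U(1),\\
E_7/Spin(12)Sp(1),\quad E_8/Spin(16),\quad E_8/E_7Sp(1),\quad\text{and the groups } G_2,\ F_4,\ E_8.
\end{gathered}\tag{$*$}
$$
Whether other submanifolds realize them was left open; see [CDO1, CD].

**Theorem B.** *A representation is, up to a trivial summand, the normal holonomy representation of a submanifold of a real space form if and only if it is an s-representation with no irreducible factor in the list $(*)$.*

Theorem B assumes neither homogeneity, completeness nor analyticity. Theorem A is proved in §§3–5 and Theorem B in §§6–7.

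## 2. Preliminaries

The ambient space is simply connected of constant curvature $c$. Write $\alpha$ for the second fundamental form and $A$ for the shape operator. Put $C=\nabla\alpha$ and $C_\xi(X)=(\nabla_XA)_\xi$. By the Codazzi equation, $C$ is totally symmetric. A submanifold has *constant principal curvatures* if $A_{\xi(t)}$ has constant spectrum for every parallel normal field along every curve.

We use these known results; see also [BCO].

**(F1)** [O1] The normal holonomy group is a product $K=\prod K_i$, and $\nu_pM=\mathfrak p_0\oplus\bigoplus\mathfrak p_i$. Each $K_i$ acts on $\mathfrak p_i$ as an irreducible s-representation and trivially on the other summands. For any s-representation $(K,\mathfrak p)$, the algebra $\mathfrak k$ is its own normalizer in $\mathfrak{so}(\mathfrak p)$.

**(F2)** [O2, O3] Let $M\subset\mathbb R^N$ be full, irreducible and homogeneous, with $\dim M\ge2$. If $\mathfrak p_0\neq0$, then $M$ lies in a sphere. If $\dim\mathfrak p_0\ge2$, it is an orbit of an s-representation.

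**(F3)** [HOT, Te, Th] A Euclidean submanifold with constant principal curvatures is open in the product of an affine subspace and a compact submanifold of a sphere. In particular, it is totally geodesic if it is minimal. A submanifold of a sphere with constant principal curvatures, whose normal holonomy is non-transitive and has no nonzero fixed vector, is open in an orbit of an s-representation.

**(F4)** [DO1] A connected Lie group of isometries of $H^N$ has a totally geodesic orbit (possibly a point), or all its orbits lie in horospheres.

For an s-representation, let $\mathfrak s=\mathfrak k\oplus\mathfrak p$ be the corresponding Cartan decomposition of noncompact type. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, $W$ the Weyl group, and $\mathfrak k_\gamma,\mathfrak p_\gamma$ the root spaces, with roots viewed in $\mathfrak a$. The action is transitive exactly when the rank $\dim\mathfrak a$ is 1.

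Let $\mathcal N$ be the kernel of the bracket $\Lambda^2\mathfrak p\to\mathfrak k$. Equivalently, $\mathcal N=\mathfrak k^\perp\subset\mathfrak{so}(\mathfrak p)$. Suppose that $\nu_pM=\mathfrak p$ and that the normal holonomy lies in $K$. In an orthonormal basis $e_a$ of $\mathfrak p$, the Ricci equation gives
$$\sum\Omega_{ab}A_aA_b=0\qquad(\Omega\in\mathcal N).\tag{1}$$
This relation persists under parallel transport. Differentiating it and using the symmetry of $C$, we get
$$\sum\Omega_{ab}\big(A_aC_b(X)-C_b(A_aX)\big)=0\qquad(\Omega\in\mathcal N).\tag{2}$$

If $\mathfrak b\subset\mathfrak p$ is abelian, the operators $A_\xi$, $\xi\in\mathfrak b$, commute by (1). A vector $X$ has *weight* $x\in\mathfrak b$ if $A_\xi X=\langle x,\xi\rangle X$ for all $\xi\in\mathfrak b$. If $X,Y,Z$ have weights $x,y,z$, then (2) gives
$$\sigma\wedge(x-y)=\sigma\wedge(y-z)=0,\qquad\text{where }\sigma=\operatorname{pr}_{\mathfrak b}C(X,Y,Z).\tag{3}$$
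So if $\sigma\ne0$, the three weights lie on a line with direction $\sigma$.

## 3. Rigid blocks

In §§3–5, $M=G\cdot p$ is homogeneous, and $K$ acts on $\mathfrak p=\nu_pM$ **without nonzero fixed vectors and with rank at least 2**. Passing to covers, we assume that $M=G/H$ is simply connected, with $G$ and $H$ connected. Put $T=T_pM$.

For $u\in\mathfrak g$, let $\Gamma_u\in\mathfrak{so}(T)\oplus\mathfrak{so}(\mathfrak p)$ send $w$ to the covariant derivative of $(\exp tu)_*w$ at $t=0$. Parallel transport along $g(t)p$, with $g(0)=e$, is $g(t)_*\circ\tau(t)$, where $\dot\tau=-\Gamma_{g^{-1}\dot g}\tau$.

On $\mathfrak p$ the map $\tau(t)$ normalizes $K$, so $\Gamma_u|_{\mathfrak p}\in\mathfrak k$ by (F1). Moreover, **these elements generate $\mathfrak k$**. Indeed, for a loop we have $g(1)\in H$, and $\Gamma$ restricts to the isotropy representation on $\mathfrak h$.

Invariance of $A$ gives $C_\xi(up)=[\Gamma_u,A_\xi]-A_{\Gamma_u\xi}$. Hence, for $Y,Z$ in the same eigenspace of $A_\xi$,
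$$\langle C(up,Y,Z),\xi\rangle=-\langle A_{\Gamma_u\xi}Y,Z\rangle.\tag{4}$$

Let $\mathfrak q$ be a sum of factors $\mathfrak p_i$, and let $V\subset T$ be $A_{\mathfrak q}$-invariant. Call $V$ *$\mathfrak q$-rigid* if, for each $\xi\in\mathfrak q$, the spectrum of $A_{k\xi}|_V$ is independent of $k\in K$. *Rigid* means $\mathfrak p$-rigid. We use the following observations.

- **(R1)** Since $K$ is connected, it suffices that these eigenvalues lie in a finite set. So rigidity passes to invariant subspaces, and it can be checked one factor at a time.
- **(R2)** If $V$ is $\mathfrak q$-rigid, then $\operatorname{tr}A_\xi|_V=0$ for $\xi\in\mathfrak q$, because this linear form is $K$-invariant.
- **(R3)** If $V$ is $\mathfrak q$-rigid, then (4) vanishes for $\xi\in\mathfrak q$ and $Y,Z\in V$. This is first-order perturbation theory for an isospectral family.
- **(R4)** If $T$ is rigid, then $M$ has constant principal curvatures, by the description of parallel transport above.

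Decompose $T$ orthogonally into minimal nonzero subspaces invariant under all shape operators, called *blocks*. Shape operators from different factors commute. So if $A_{\mathfrak q}$ has a common eigenvector in a block, it acts on that whole block by scalars.

**Lemma 1.** *Write $\mathfrak p=\mathfrak q\oplus\mathfrak q'$, each summand a sum of factors. If $A_{\mathfrak q'}$ is not scalar on a block $V$, then $V$ is $\mathfrak q$-rigid.*

*Proof.* Take $\xi$ in the open dense subset of $\mathfrak q$ where the eigenvalues of $A_\xi|_V$ have locally constant multiplicity. Let $\lambda$ be one of these smooth eigenvalue functions and $U\subset V$ its eigenspace at $\xi$. For a unit vector $Y\in U$, put $b=C_\xi(Y)Y$. By (4),
$$\langle b,up\rangle=-d\lambda_\xi(\Gamma_u\xi),$$
so $b$ does not depend on $Y$.

The space $U$ is $A_{\mathfrak q'}$-invariant. For $\eta\in\mathfrak q'$, let $\mu(\eta)$ be the largest eigenvalue of $A_\eta|_U$, let $Y$ be a corresponding unit eigenvector, and put $b_\eta=C_\eta(Y)Y$. The function $\mu$ is Lipschitz. Wherever it is differentiable, (4) gives $\langle b_\eta,up\rangle=-d\mu_\eta(\Gamma_u\eta)$. Killing fields are divergence free, so $b_\eta$ has mean zero over the unit sphere of $\mathfrak q'$.

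Take $\Omega=\xi\wedge\eta$ in (2), apply the operator to $Y$, and pair with $Y$. This gives
$$(A_\eta-\mu(\eta))\,b=(A_\xi-\lambda(\xi))\,b_\eta .$$
Averaging over unit $\eta$ yields $\bar\mu\, b=0$, where $\bar\mu$ is the mean of $\mu$. Now $\mu(\eta)+\mu(-\eta)$ is the difference between the extreme eigenvalues of $A_\eta|_U$. It is not identically zero, so $\bar\mu>0$ and $b=0$.

Thus the polynomials $\operatorname{tr}(A_\xi|_V)^m$ on $\mathfrak q$ are annihilated by all $\Gamma_u$, and hence are $K$-invariant. ∎

**Lemma 2.** *If $\mathfrak p_i$ has rank at least 2 and $A_{\mathfrak p_i}$ is not scalar on a block $V$, then $V$ is $\mathfrak p_i$-rigid.*

*Proof.* In this proof $K,\mathfrak p,\mathfrak a,W$ refer to the $i$-th factor. Let $U\subset V$ be a minimal nonzero $A_{\mathfrak p}$-invariant subspace; then $\dim U\ge2$. Write $A_\xi|_U=\langle h,\xi\rangle I+S_\xi$ with $S_\xi$ traceless.

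*Step 1: for any root $\gamma$, the spaces $\mathfrak k_\beta$ with $\beta\notin\mathbb R\gamma$ generate $\mathfrak k$.* Their sum is the orthogonal complement of the centralizer in $\mathfrak k$ of $\gamma^\perp\subset\mathfrak a$. The sum is normalized by this centralizer, so it generates an ideal. The complementary ideal annihilates $\gamma^\perp\ne0$. Its space of fixed vectors is $K$-invariant, hence is all of $\mathfrak p$. So the complementary ideal is zero.

*Step 2: the spectrum of $S_{k\xi}$ is independent of $k$.* On some open subset of $K$, the distinct weights $\lambda_j(k)\in\mathfrak a$ of $a\mapsto A_{ka}|_U$ and their projections $P_j(k)$ are smooth. View $u\in\mathfrak k_\beta$ as a left-invariant vector field. For a unit vector $Y$ of weight $\lambda_j$,
$$\langle u\lambda_j,a\rangle=\langle A_{k[u,a]}Y,Y\rangle .$$
This vanishes for $a\perp\beta$, so $u\lambda_j\in\mathbb R\beta$.

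Fix a point $k_0$ of this open set. Join $j$ to $l\neq j$ if $P_jA_{ke}P_l\ne0$ at $k_0$ for some root $\gamma$ and some $e\in\mathfrak p_\gamma$. This condition persists near $k_0$. Since $A_{ke}$ commutes with $A_{ka}$ for $a\perp\gamma$, we have $\lambda_j-\lambda_l=f\gamma$ near $k_0$, for a function $f$. Hence $uf=0$ for $u\in\mathfrak k_\beta$ and $\beta\notin\mathbb R\gamma$. By Step 1, $f$ is locally constant.

By minimality of $U$, the resulting graph is connected. So all differences of weights, and hence all weights of $S$, are constant near $k_0$. By analyticity, the characteristic polynomial of $S_{ka}$ is constant on $K$.

*Step 3: $h=0$.* The weights of $S_{\mathfrak a}$ form a $W$-invariant set containing a nonzero vector. Since $W$ is irreducible, the weights of $A_{\mathfrak a}|_U$ do not lie on an affine line.

Let $X=up\in T$ and the unit vector $Y\in U$ have weights $x$ and $y$. By (4) and Step 2,
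$$\operatorname{pr}_{\mathfrak a}C(X,Y,Y)=\operatorname{pr}_{\mathfrak a}\Gamma_uh=:\sigma,$$
independently of $Y$. If $\sigma\ne0$, then (3) puts every such $y$ on the line $x+\mathbb R\sigma$, which is impossible. By linearity, $\Gamma_uh\perp\mathfrak a$ for all $u$. As $\mathfrak a$ is arbitrary, $h$ is $K$-fixed, so $h=0$. ∎

Call a block *$i$-pure* if $\mathfrak p_i$ has rank one and $A_\eta$ vanishes on the block for all $\eta\perp\mathfrak p_i$. Call it *special* if it is a line on which $A_\xi=\langle h,\xi\rangle$, where $h\ne0$ lies in no factor of rank one.

**Corollary 3.** *Every block is rigid, pure or special.*

*Proof.* This is clear for lines. On any other block, some $\mathfrak p_i$ is non-scalar, so the block is $\mathfrak p_i^\perp$-rigid by Lemma 1. It is rigid if another factor is also non-scalar (Lemma 1), or if $\mathfrak p_i$ has rank at least 2 (Lemma 2). Otherwise it is $i$-pure by (R2). ∎

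**Lemma 4.** *If $c<0$, there are no rigid blocks.*

*Proof.* Since $M$ is not totally geodesic, (F4) provides a function $f$, constant on $M$, whose ambient Hessian is positive definite along $M$. One takes the squared distance to a totally geodesic orbit, or the exponential of a Busemann function. Then $A_{\operatorname{grad}f}$ is negative definite, and (R2) applies. ∎

## 4. There are no special blocks

Suppose there is a special block. Choose one with $|h|$ maximal; the use of a longest curvature normal comes from [O2, DO2]. Let $h^i\in\mathfrak p_i$ be the components of $h$, and put
$$E=\{Y\in T:A_\xi Y=\langle h,\xi\rangle Y\text{ for all }\xi\},\qquad \alpha^h=\alpha-\langle\cdot,\cdot\rangle h.$$
Then $E=\ker\alpha^h$ is a sum of blocks. Since $H$ is connected, $h$ and $E$ extend $G$-invariantly over $M$. For a section $Y$ of $E$,
$$C(X,Y,Z)=\langle Y,Z\rangle\nabla^\perp_Xh-\alpha^h(\nabla_XY,Z).\tag{5}$$
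By the symmetry of $C$, there is an invariant section $\kappa$ of $E^\perp$ such that
$$(\nabla_{Y'}Y)^{E^\perp}=\langle Y,Y'\rangle\kappa,\qquad \nabla^\perp_Xh=-\alpha^h(\kappa,X)\qquad(Y,Y'\in E,\ X\perp E).\tag{6}$$

Let $T_r$ be the sum of the rigid blocks of dimension at least 2.

**Step 1: $\kappa\in T_r$.** Each $|h^i|$ is constant on $M$, so (6) gives
$$A_{h^i}\kappa=|h^i|^2\kappa,\qquad A_h\kappa=|h|^2\kappa.\tag{7}$$
The component of $\kappa$ in each block also satisfies (7). It vanishes on a rigid line, where $A=0$. It vanishes on a $j$-pure block, because $h^i\neq0$ for some $i\ne j$. On a special block with vector $h'\ne h$, it vanishes because $\langle h',h\rangle<|h|^2$.

**Step 2: for a section $Y$ of $E$, the endomorphism $PX=(\nabla_XY)^{E^\perp}$ of $E^\perp$ and its transpose vanish on $T_r$.**

Put $\bar h(k)=\operatorname{pr}_{\mathfrak a}(k^{-1}h)$ and $\mathfrak a_h=\bigoplus_{h^i\ne0}\mathfrak a_i$. Note that $\dim\mathfrak a_h\ge2$. For $0\ne a\in\mathfrak a_h$, the function $k\mapsto\langle h,ka\rangle$ is analytic, nonzero and of mean zero. Hence the values of $\bar h$ on any nonempty open set affinely span $\mathfrak a_h$.

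Choose a connected open set $O\subset K$ on which the weights of $a\mapsto A_{ka}$ on all blocks are smooth, any two being identical or nowhere equal. The weights on rigid blocks are constant. Let $\omega\ne0$ be a weight of $T_r$, and let $\mu\not\equiv\omega$ be a weight of a block $V\subset E^\perp$. We claim that $\bar h,\omega,\mu$ cannot be collinear on an open subset of $O$. Suppose they are.

- *$V$ is rigid.* Then $\bar h$ stays on a fixed line, which is impossible.
- *$V$ is $j$-pure.* Then $\mu$ depends only on the component $k_j$ of $k$. Varying the other components shows that the direction of the line through $\omega$ and $\mu$ contains every $\mathfrak a_i$ with $i\ne j$ and $h^i\ne0$. So this line is orthogonal to $\mathfrak a_j$, and $\dim\mathfrak a_h\ge2$ forces $h^j\ne0$. But then the $\mathfrak a_j$-component of $\bar h$ equals that of $\omega$ on an open set, which is impossible.
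- *$V$ is special, with vector $h'\ne h$.* By analyticity, $\bar h,\bar h',\omega$ are collinear on all of $K$. Right translation by the normalizer of $\mathfrak a$ shows that, for generic $k$, the line through $\bar h(k)\neq\bar h'(k)$ contains $W\omega$. This orbit has at least two points, so again $\bar h$ stays on a fixed line.

This proves the claim. Shrink $O$ so that all these triples are affinely independent and $\bar h\ne\omega$ throughout.

For $k\in O$, let $X\in T_r$ have weight $\omega\ne0$, and let $Z\in E^\perp$ have weight $\mu$. By (5),
$$\operatorname{pr}_{\mathfrak a}k^{-1}C(Y,X,Z)=\langle PX,Z\rangle(\bar h-\mu)=\langle PZ,X\rangle(\bar h-\omega).$$
If $\mu\ne\omega$, both coefficients vanish by independence. If $\mu=\omega$, the left side vanishes by (4) and (R3), so both coefficients vanish again.

Thus $P$ and $P^t$ annihilate $A_{ka}T_r$ for $k\in O$ and $a\in\mathfrak a$. These vectors $ka$ span $\mathfrak p$, and $A_{\mathfrak p}T_r$ spans $T_r$. This proves Step 2.

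**Step 3: $\kappa=0$.** If $c<0$, this follows from Step 1 and Lemma 4. In general, Steps 1 and 2 and (6) show that, for every section $Y$ of $E$,
$$\nabla_\kappa Y\in E,\qquad \langle\nabla_XY,\kappa\rangle=|\kappa|^2\langle X,Y\rangle\quad\text{for all }X.$$
Also $|\kappa|$ is constant. For a unit section $Y$ it follows that
$$\langle\nabla_\kappa\nabla_YY,\kappa\rangle=\langle\nabla_Y\nabla_\kappa Y,\kappa\rangle=0,\qquad\langle\nabla_{[\kappa,Y]}Y,\kappa\rangle=|\kappa|^4 .$$
So $\langle R(\kappa,Y)Y,\kappa\rangle=-|\kappa|^4$. By the Gauss equation and (7), this also equals $(c+|h|^2)|\kappa|^2$. Hence $\kappa=0$ when $c\ge0$ as well.

**Step 4: the contradiction.** Now $\nabla^\perp_Xh=0$ for $X\perp E$. If $\dim E\ge2$, then (5) and the symmetry of $C$ give the same for $X\in E$. Then $h$ is parallel, which is impossible.

So $E$ is spanned by an invariant unit field $Y$ with $\nabla_YY=0$. For vector fields $X\perp Y$ we have $[X,Y]\perp Y$, and $R^\perp(X,Y)=0$ by the Ricci equation. Therefore $\nabla^\perp_Y$ preserves the space of invariant normal fields that are parallel along $Y^\perp$.

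Evaluation at $p$ identifies this space with a subspace $F\subset\mathfrak p$ containing $h$. On $F$, the operator $\Gamma_u$ acts as $\langle up,Y\rangle\nabla_Y^\perp$. So $F$ is $K$-invariant and $\dim\mathfrak k|_F\le1$. By (F1), $F$ is a single factor with group $SO(2)$, which has rank one. This contradicts the choice of $h$. ∎

## 5. Pure blocks and the proof of Theorem A

Every block is now rigid or pure. Fix a factor $\mathfrak p_i$ of rank one, and put $\mathfrak q=\mathfrak p_i^\perp\neq0$. The sum of the $i$-pure blocks is $D=\bigcap_{\eta\in\mathfrak q}\ker A_\eta$. Suppose $D\ne0$.

Since the subbundle determined by $\mathfrak q$ is not flat, $D^\perp\ne0$. Every block in $D^\perp$ is rigid or $j$-pure with $j\ne i$. Hence **$D^\perp$ is $\mathfrak p_i$-rigid**.

Extend $D$ invariantly. For a section $Y$ of $D$ and $\eta\in\mathfrak q$, we have $C_\eta(X)Y=-A_\eta\nabla_XY$. The symmetry of $C$ then shows that $D$ is totally geodesic. It also shows that $P_YX=(\nabla_XY)^{D^\perp}$ satisfies, on $D^\perp$,
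$$C_\eta(Y)=-A_\eta P_Y=-P_Y^tA_\eta.\tag{8}$$

Take a unit speed geodesic in a leaf of $D$, with velocity $Y$. Put $P=P_Y$ and $\zeta=\alpha(Y,Y)\in\mathfrak p_i$. The Riccati equation of a totally geodesic foliation and the Gauss equation give
$$\dot P+P^2+cI+A_\zeta=0\quad\text{on }D^\perp.$$

Let $Q=\sum A_{\eta_a}^2|_{D^\perp}$, for an orthonormal basis $\eta_a$ of $\mathfrak q$. It is positive definite, and $\dot Q=-P^tQ-QP$ by (8). By homogeneity $\operatorname{tr}Q^{-1}$ is constant, so $\operatorname{tr}(PQ^{-1})=0$. Differentiating again gives
$$\operatorname{tr}(PQ^{-1}P^t)=c\operatorname{tr}Q^{-1}+\operatorname{tr}(A_\zeta Q^{-1}).$$
The eigenspaces of $Q$ are $A_{\mathfrak p_i}$-invariant, so the last term vanishes by (R1) and (R2). Thus
$$\operatorname{tr}(P_YQ^{-1}P_Y^t)=c\operatorname{tr}Q^{-1}\qquad(Y\in D,\ |Y|=1).\tag{9}$$

**Lemma 5.** *If $c>0$, then $D$ is rigid.*

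*Proof.* Let $\xi\in\mathfrak p_i$ and $Y\in D$ be unit vectors with $A_\xi Y=\lambda Y$. By (9), $P_Y\ne0$. By (8), $C_\eta(Y)|_{D^\perp}\ne0$ for some $\eta$ in the fixed basis $\{\eta_a\}$.

Use the abelian plane spanned by $\xi$ and $\eta$, with the corresponding coordinates. There are weight vectors $X,Z\in D^\perp$ such that the projection $\sigma=(\sigma_1,\sigma_2)$ of $C(Y,X,Z)$ has $\sigma_2\ne0$. Since $D^\perp$ is $\mathfrak p_i$-rigid, their weights $x,z$ lie in a finite subset of $\mathbb R^2$ independent of $\xi$.

By (3), the points $x$, $z$ and $(\lambda,0)$ lie on a line with direction $\sigma$, transverse to the first axis. If $x\ne z$, they determine this line and hence $\lambda$. If $x=z$, then $\sigma_1=0$ by (R3), so $\lambda=x_1$. Thus $\lambda$ lies in a finite set independent of $\xi$, and (R1) applies. ∎

**Proof of Theorem A.** Suppose that the normal holonomy is not transitive. By (F2), we may assume in (i) and (ii) that it has no nonzero fixed vector. In (iii) we assume this in order to reach a contradiction.

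(i) By Corollary 3, §4 and Lemma 5, all blocks are rigid. By (R4) and (F3), $M$ is open in an orbit of an s-representation. Being complete, it is the whole orbit.

(ii) If some $D\ne0$, then (9) gives $P_Y=0$ for all $Y$, so $D$ is parallel. Since $\alpha(D,D^\perp)=0$, Moore's lemma splits $M$ as an extrinsic product, contrary to assumption. So all blocks are rigid. Then $M$ is minimal by (R2) and has constant principal curvatures. By (F3) it is totally geodesic, a contradiction.

(iii) Equation (9) excludes pure blocks, Lemma 4 excludes rigid blocks, and §4 excludes special blocks. This contradicts Corollary 3. ∎

## 6. Shape operators for the eleven representations

From now on, $(K,\mathfrak p)$ belongs to $(*)$, and no homogeneity is assumed. The real Lie algebra $\mathfrak s$ is simple. Consider
$$L=\mathfrak p\,t\oplus\mathfrak k\,t^2\oplus\mathfrak p\,t^3\oplus\cdots\subset\mathfrak s[t].$$

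**Lemma 6.** *The Lie algebra $L$ is generated by $\mathfrak pt$, with defining relations $\mathcal N$.*

*Proof.* By [Ka, Ch. 8], $L_{\mathbb C}$ is the positive part of an untwisted affine Lie algebra, graded by giving certain marked simple roots degree 1 and the others degree 0. The marked nodes are:

- the extending node, for the three groups;
- two end nodes of $\tilde E_6$, for $E_6/Spin(10)U(1)$;
- one node with coefficient 2, in the remaining cases.

All marked roots are long, except for $F_4/Spin(9)$, where the marked root and its only neighbour are both short. So $s_i\gamma_j=\gamma_i+\gamma_j$ whenever the simple root $\gamma_i$ is marked and $\gamma_j$ is adjacent to it.

The Garland–Lepowsky theorem [GL] indexes the irreducible summands of $H_m(L_{\mathbb C})$ by the Weyl group elements of length $m$ whose inversion roots all have positive degree. The degree of a summand is the sum of the degrees of those roots. For $m=1$ this is 1. For $m=2$ the roots are $\gamma_i$ and $s_i\gamma_j$, with $i$ marked and $j$ adjacent or marked, so the degree is 2.

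For a positively graded Lie algebra, $H_1$ and $H_2$ give the minimal generators and relations. So all relations are quadratic, and they form $\mathcal N$. ∎

**Proposition 7.** *Suppose $\nu M$ has fibre $\mathfrak p$ and holonomy contained in $K$. After restricting to a suitable open subset, there are smooth data as follows:*

- *an orthogonal decomposition $TM=\bigoplus T_h$, indexed by everywhere distinct normal fields $h$;*
- *distinct positive functions $t_1,\dots,t_m$;*
- *commuting nonzero representations $\pi_j$ of $\mathfrak s$ preserving each $T_h$, with $\pi_j(\mathfrak p)$ symmetric and $\pi_j(\mathfrak k)$ skew.*

*They satisfy*
$$A_\xi=\langle h,\xi\rangle I+S_\xi\ \text{ on }T_h,\qquad S_\xi=\sum t_j\pi_j(\xi).\tag{10}$$
*Moreover, for some endomorphisms $v_X$ depending linearly on $X$,*
$$C_\xi(X)=[v_X,A_\xi]+\Delta_\xi(X),\qquad \Delta_\xi(X)|_{T_h}=\langle\nabla_X^\perp h,\xi\rangle I+\sum dt_j(X)\pi_j(\xi).\tag{11}$$

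*Proof.* By (1) and Lemma 6, $A$ extends at each point to a representation of $L$. Its image $\mathfrak l$ is closed under transposition, so it is reductive. Transposition preserves its centre and each simple ideal.

Let $\psi$ be the projection of $L$ onto a simple ideal. Since $[t^2x,y]=[x,t^2y]$, multiplication by $t^2$ preserves $\ker\psi$. It therefore induces an element of the centroid of that ideal. This element commutes with the Cartan involution, so it is a real scalar $\tau$.

The algebra $L/(t^2-\tau)L$ is nilpotent if $\tau=0$, and is the compact dual of $\mathfrak s$ if $\tau<0$. Neither maps onto a simple algebra containing nonzero symmetric matrices. So $\tau=t_j^2>0$, and $\psi$ is evaluation at $t=t_j$ followed by an isomorphism $\pi_j$ from $\mathfrak s$. Different ideals have different $t_j$, since $L$ maps onto their direct sum. Diagonalizing the central parts of the $A_\xi$ gives (10).

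Restrict to an open set on which $\dim\mathfrak l$, $\dim[\mathfrak l,\mathfrak l]$ and the multiplicities of the central parts are constant. The operator induced by $t^2$ on $[\mathfrak l,\mathfrak l]$ is then smooth, with eigenvalues of constant multiplicity. So all the data are smooth.

Along a curve, trivialize the bundles by parallel transport. By Whitehead's lemma, the decomposition together with the representation of the semisimple algebra $\mathfrak s^{\oplus m}$ varies only by conjugation. Differentiating (10) gives (11). ∎

**Lemma 8.** *If $\pi_j|_{T_h}\ne0$, then $\phi=1/t_j$ satisfies*
$$\nabla_X^\perp(\phi h)=\alpha(X,\nabla\phi).\tag{12}$$

*Proof.* Fix $X$ and substitute (11) in (2). Using (1), we get
$$\sum\Omega_{ab}\big(A_a\Delta_b(X)-\Delta_b(A_aX)\big)=\sum\Omega_{ab}\,[\,v_{A_aX}-A_av_X,\ A_b\,].$$

Let $\Pi$ be the orthogonal projection from $\operatorname{End}(T)$ onto $\pi_j(\mathfrak s)|_{T_h}\cong\mathfrak s$. It satisfies $\Pi[B,A_b]=t_j[\Pi B,e_b]$. It annihilates the identity and $\pi_i(\mathfrak s)$ for $i\neq j$. It also annihilates $\pi_i(\xi)\pi_l(\eta)$ for $i\ne l$. Indeed, in the trace of $\pi_i(\xi)\pi_l(\eta)\pi_j(z)$, one factor is a sum of commutators of operators commuting with the other two factors. Finally, $\sum\Omega_{ab}\pi_i(e_a)\pi_i(e_b)=0$.

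Apply $\Pi$ and take $\mathfrak p$-components. We obtain a linear map $y:\mathfrak p\to\mathfrak k$ such that
$$\sum\Omega_{ab}\langle\ell,e_b\rangle e_a=\sum\Omega_{ab}[y(e_a),e_b]\qquad(\Omega\in\mathcal N),\tag{13}$$
where
$$\ell=t_j\nabla_X^\perp h-dt_j(X)h+\alpha(X,\nabla t_j).$$
Equation (12) says exactly that $\ell=0$.

In rank at least 2, take $\Omega\in\Lambda^2\mathfrak a$. The left side of (13) lies in $\mathfrak a$ and the right side is orthogonal to $\mathfrak a$. So $\ell\perp\mathfrak a$ for every $\mathfrak a$, and $\ell=0$.

For $Spin(9)$, the solutions $(\ell,y)$ of (13) form a $K$-module. If some solution has $\ell\ne0$, then every $\ell\in\mathfrak p$ occurs, and $y$ can be chosen linearly and equivariantly in $\ell$. Since $\mathfrak k$ occurs once in $\mathfrak p\otimes\mathfrak p=\bigoplus_{i=0}^4\Lambda^i\mathbb R^9$, this $y$ is a multiple of $\operatorname{ad}\ell$. The right side of (13) then vanishes by the Jacobi identity. So $\Omega\ell=0$ for all $\ell$ and all $\Omega\in\mathcal N$, which is absurd. ∎

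**Lemma 9.** *If one of the fields $h$ is identically zero, then $T_0$ is totally geodesic.*

*Proof.* Fix a point and an index $h\ne0$. Put $U=\operatorname{Hom}(T_h,\operatorname{End}T_0)$. Define $\beta\in U$ by $\langle\beta_ZX,Y\rangle=\langle\nabla_XY,Z\rangle$, for sections $X,Y$ of $T_0$ and $Z\in T_h$. We must show that $\beta=0$.

Differentiating $\alpha(T_0,T_h)=0$ shows that the compression of $C_\xi(Z)$ to $T_0$ is $A_\xi\beta_Z-\beta_{A_\xi Z}$. If $\pi_j|_{T_0}\ne0$, then (12) gives $\alpha(\cdot,\nabla t_j)=0$. So $\nabla t_j$ is annihilated by $\mathfrak l$, and lies in $T_0$. Hence $\Delta_\xi(Z)|_{T_0}=0$.

By (11), there is therefore $v\in U$ with
$$\langle h,\xi\rangle\beta-B_\xi\beta=\delta_\xi v\qquad(\xi\in\mathfrak p),\tag{14}$$
where $(B_\xi\beta)_Z=S_\xi\beta_Z-\beta_{S_\xi Z}$ and $(\delta_\xi v)_Z=[S_\xi,v_Z]$. Both $B$ and $\delta$ are equivariant for the action of $\mathfrak k$ through $\sum\pi_j$.

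Suppose $\beta\ne0$, and complexify. Choose $k\in\mathfrak k$ with $kh\ne0$, and put $g_s=\exp(isk)$. Since $h$ is real, $|g_sh|\to\infty$ as $s\to\infty$. Transform (14) by $g_s$, divide by $|g_sh|\,|g_s\beta|$, and pass to a convergent subsequence. The maps $\xi\mapsto\delta_\xi v$ form a closed linear subspace, so in the limit
$$\langle h',\xi\rangle\beta'=\delta_\xi v',\qquad h'\ne0,\quad\beta'\ne0.\tag{15}$$

Let $\mathfrak m\subset\mathfrak p_{\mathbb C}$ be the hyperplane $\langle h',\cdot\rangle=0$. We claim that $[\mathfrak m,\mathfrak m]=\mathfrak k_{\mathbb C}$. Otherwise some nonzero $\theta\in\mathfrak k_{\mathbb C}$, viewed as a 2-form, vanishes on $\mathfrak m$, and so is decomposable. Then $\theta\otimes\theta$ is an algebraic curvature tensor with values in $\mathfrak k_{\mathbb C}$. But every such tensor is a multiple of the curvature tensor of the symmetric space, whose image is all of $\mathfrak k_{\mathbb C}$. This is Simons's theorem [Si] in rank at least 2, and [Al, BG] for $Spin(9)$. The claim follows.

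Let $U'\subset U_{\mathbb C}$ be the common kernel of $\delta_{\mathfrak m}$. The commutator $[\delta_\xi,\delta_\eta]$ depends linearly on $[\xi,\eta]$, so by the claim all these commutators annihilate $U'$. Hence $U'$ is invariant under every $\delta_\xi$, and these operators commute on $U'$. They generate a quotient of $\mathfrak s_{\mathbb C}^{\oplus m}$, so they vanish on $U'$. Since $v'\in U'$, this contradicts (15). ∎

## 7. Proof of Theorem B

The "if" direction follows from [HO] by taking extrinsic products. By (F1), it remains to show that no $(K,\mathfrak p)$ in $(*)$ occurs as a factor. Suppose one does.

Call a submanifold of a space form *admissible* if its normal bundle is a parallel orthogonal sum $\nu_0\oplus\nu_1$ with the following properties. The bundle $\nu_0$ is flat. The bundle $\nu_1$ has fibre $\mathfrak p$, holonomy contained in $K$, and nowhere vanishing curvature. Admissibility passes to open subsets. It is also preserved by local conformal maps between space forms, since these preserve the normal connection after rescaling normal vectors.

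Admissible submanifolds exist. Restrict the given submanifold to a small open set on which the factor $\nu_1$ has nonzero curvature, and map it conformally into Euclidean space. If $\nu_1^\perp\ne0$, pass to a piece of the tube
$$\{x+\varepsilon\eta:\ \eta\in(\nu_1^\perp)_x,\ |\eta|=1\}.$$
Its normal bundle is the parallel sum of $\mathbb R\eta$ and the pullback of $\nu_1$.

Choose an admissible $M$ **of least dimension**. We shrink $M$ freely.

**Reduction principle.** *Let $\mathcal E$ be an integrable distribution, invariant under all shape operators, on which they do not all commute. If its leaves are totally umbilical in $M$ or have codimension at most one, then $\mathcal E=TM$.*

Indeed, since $\alpha(\mathcal E,\mathcal E^\perp)=0$, the normal bundle of a leaf is the parallel sum $\mathcal E^\perp\oplus\nu_0\oplus\nu_1$. By the Ricci equation, $\mathcal E^\perp$ is flat and $\nu_1$ is not. So a piece of a leaf is admissible.

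**Step 1: commuting Codazzi tensors.** Let $\Phi$ be a symmetric Codazzi tensor commuting with all shape operators. Where its multiplicities are constant, its eigendistributions are integrable with umbilical leaves [Be, 16.11]. On one of them the shape operators do not commute. By the reduction principle, $\Phi$ is scalar. By the Codazzi equation, the scalar is constant.

In particular, this applies to $A_\zeta$ for every parallel section $\zeta$ of $\nu_0$. Viewed in Euclidean space, $M$ therefore lies in an affine subspace or round sphere in which its normal bundle is $\nu_1$. After a stereographic projection, we may assume that $M\subset\mathbb R^N$ and $\nu M=\nu_1$.

**Step 2: a conformal change.** Apply Proposition 7. Since $\nu_1$ is not flat, $\pi_j|_{T_h}\ne0$ for some $j$ and $h$. Put $\phi=1/t_j$ and
$$F=\nabla\phi-\phi h:M\to\mathbb R^N.$$
This is a Combescure transform, as in [DT]. By (12), $dF=\operatorname{Hess}\phi+\phi A_h$ is a symmetric endomorphism of $TM$. The tangent and normal parts of $d(dF)=0$ say that it is a Codazzi tensor commuting with all shape operators.

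By Step 1, $F=2ax+b$ for constants $a\in\mathbb R$ and $b\in\mathbb R^N$. So $\phi$ is the restriction of a function $a|x|^2+\langle b,x\rangle+e$, whose gradient has normal part $-\phi h$.

Near $M$, the metric $\phi^{-2}g_{\rm Eucl}$ has constant curvature $c=4ae-|b|^2$. In this metric the shape operator of the normal vector $\phi\xi$ is $\phi(A_\xi-\langle h,\xi\rangle I)$. We pass to this space form. Then $h=0$, and the shape operators do not commute on $T_0$.

**Step 3: constant principal curvatures.** Lemma 9 and the reduction principle give $T_0=TM$. By (12), $\alpha(\cdot,\nabla t_j)=0$ for every $j$. If $\nabla t_j\ne0$ somewhere, the level hypersurfaces of $t_j$ contradict the reduction principle. So all $t_j$ are constant, and
$$A_\xi=\sum t_j\pi_j(\xi),\qquad C_\xi(X)=[v_X,A_\xi].$$
Thus $M$ is minimal and has constant principal curvatures.

Also $[A_\xi,A_\eta]=\sum t_j^2\pi_j([\xi,\eta])$, and $\sum t_j^2\pi_j$ is injective on $\mathfrak k$. So the normal curvature spans $\mathfrak k$, and the normal holonomy is exactly $K$.

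**Step 4: the case $Spin(9)$.** A nonzero $\xi\in\mathfrak p$ is conjugate in $\mathfrak f_4(\mathbb C)$ to a multiple of the coroot of a short root. Every nontrivial representation of $\mathfrak f_4$ has all short roots among its weights. Hence $\pi_j(\xi)$ has at least five distinct eigenvalues on every nontrivial $\pi_j$-module. Restricting to a suitable joint eigenspace of the other $\pi_l(\xi)$ shows that $A_\xi$ also has at least five.

Since $K$ is transitive, a small tube around $M$ is an isoparametric hypersurface. It has at least six distinct principal curvatures, one of multiplicity 15. For $c\le0$, Cartan's theorem allows at most two. For $c>0$ there are at most six [Mü], and if there are six, their multiplicities are at most 2 [Ab]. This is a contradiction.

**Step 5: rank at least 2.** We first show that $c\ge0$, using a Cartan-type identity.

The weights of $A_{\mathfrak a}$ form a $W$-invariant set containing a nonzero vector. A unit vector $X$ of weight $x$ satisfies $\alpha(X,X)=x$, because $A_{[k,a]}=[\sum\pi_j(k),A_a]$ for $k\in\mathfrak k$ and $a\in\mathfrak a$.

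Let $X,Y$ be unit vectors of distinct weights $x,y$. Let $Z_l$ be an orthonormal basis of weight vectors, with weights $z_l$. Choose $\xi\in\mathfrak a$ separating the weights, and put $c_l=\langle C(X,Y,Z_l),\xi\rangle$. The spectrum of $A_\xi$ is constant under parallel transport. First- and second-order perturbation theory along geodesics therefore give $c_l=0$ for $z_l\in\{x,y\}$, and
$$\langle(\nabla_XC)(X,Y,Y),\xi\rangle=-2\sum_{z_l\ne x,y}\frac{c_l^2}{\langle y-z_l,\xi\rangle}.$$

Subtract the same formula with $X$ and $Y$ interchanged. By the commutation formula for $\nabla^2\alpha$ and the Gauss and Ricci equations, the difference of the left sides is
$$\langle y-x,\xi\rangle\big(c+\langle x,y\rangle-2|\alpha(X,Y)|^2\big).$$
Hence
$$c+\langle x,y\rangle=2|\alpha(X,Y)|^2+2\sum_{z_l\ne x,y}\frac{c_l^2}{\langle x-z_l,\xi\rangle\langle y-z_l,\xi\rangle}.\tag{16}$$
By (3), only weights on the line through $x$ and $y$ contribute.

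Take $x$ to be a shortest nonzero weight. If $0$ is a weight, take $y=0$. Otherwise take $y\in Wx$ with $\langle x,y\rangle<0$. In both cases no weight lies strictly between $x$ and $y$. So the right side of (16) is nonnegative, and $c\ge0$.

Since $M$ is minimal and not totally geodesic, (F3) excludes $c=0$. So $c>0$, and by (F3) $M$ is open in an orbit of an s-representation. By analyticity, that orbit has normal holonomy $(K,\mathfrak p)$. By [HO] this is impossible for the representations in $(*)$. This completes the proof of Theorem B. ∎
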